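# The sharp rate of nonlinear enhanced dissipation near the 2D Couette flow

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine how fast the streamwise dependence of a perturbation of the Couette flow on $\mathbb T\times\mathbb R$ decays under the 2D Navier–Stokes equations. For small Gevrey-$\frac1s$ data, $\frac12\le s<1$, of size independent of the viscosity $\nu$, Kelvin's linear rate $e^{-c\nu t^3}$ holds up to the time $\nu^{-1/(3-s)}$. Two slower super-exponential regimes follow. We prove matching upper and lower bounds on the exponent, uniformly in time, viscosity and amplitude, and we also treat $0\le s<\frac12$ below the known stability thresholds. For fixed $\nu$, we show that the nonzero modes of every solution of finite energy and enstrophy are bounded by $\exp[-(\frac2{\sqrt3}-o(1))\sqrt{\nu t^3\log t}\,]$, and that the constant is sharp for generic data. Kelvin's rate therefore fails for the nonlinear problem.

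## 1. Introduction

Let $\omega$ be the vorticity of a perturbation of the Couette flow $(y,0)$, with $(x,y)\in\mathbb T\times\mathbb R$ and $\nu=\mathbf{Re}^{-1}\in(0,1]$:
$$\partial_t\omega+y\partial_x\omega+U\cdot\nabla\omega=\nu\Delta\omega,\qquad U=(-\partial_y\psi,\partial_x\psi),\quad \Delta\psi=\omega,\quad \omega(0)=\omega_{in}.\tag{1.1}$$
Kelvin [K] solved the linearized equation:
$$\hat\omega_k(t,\xi)=\hat\omega_k(0,\xi+kt)\exp\Big[-\nu\int_0^t\big(k^2+(\xi+k\tau)^2\big)d\tau\Big].\tag{1.2}$$
At the linear level, the $x$-dependent part $\omega_{\neq}$ thus decays like $e^{-c\nu t^3}$.

Building on the inviscid theory [BM], Bedrossian, Masmoudi and Vicol [BMV] proved nonlinear stability, uniformly in $\nu$, for small Gevrey-$\frac1s$ data with $s>\frac12$. Their decay rate is $\langle\nu t^3\rangle^{-\alpha}$, and their Remark 1 leaves open whether the linear rate survives. Sobolev data were treated in [BVW] at size $\nu^{1/2}$ and in [MZ] at size $\nu^{1/3}$. The closest result to ours is due to Li, Masmoudi and Zhao [LMZ]. They reached $s=\frac12$, which is the critical index for the Euler equations [DM], and covered $s<\frac12$ for $\nu$-dependent sizes. Their rate $e^{-c\nu^{1/3}t}$ is, to our knowledge, the best available.

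The true rate lies between this one and Kelvin's. The reason is that the $x$-average of the perturbation is long-lived and keeps unmixing the other modes. Its component at frequency $L$ has size about $\epsilon e^{-\lambda L^s-\nu tL^2}$, and one interaction with it undoes $L$ time units of mixing. At late times, $t/L$ such interactions cost less than the damping in (1.2). Optimizing in $L$ suggests the exponent defined next.

### 1.1 Statement of the theorems

Fix $s\in[0,1)$. Let $X$ and $X^\lambda$ be the spaces of real vorticities with norms
$$\|\omega\|_X=\|U\|_2+\|\omega\|_2,\qquad \|\omega\|_{X^\lambda}=\|U\|_2+\|\omega\|_{\mathcal G^\lambda},\qquad\text{where } \|\omega\|_{\mathcal G^\lambda}=\|e^{\lambda|\nabla|^s}\omega\|_{H^{11}}.$$
Let $u_0$ be the $x$-average of $U^x$. As in [BMV], the profile of the solution is
$$f(t,x,y)=\omega(t,x+ty+\Phi(t,y),y),\qquad \Phi(t)=\int_0^te^{\nu(t-\tau)\partial_y^2}u_0(\tau)\,d\tau .$$
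Put $\beta=\max\{0,\frac{1-2s}{3-3s}\}$, so that $\beta=0$ for $s\ge\frac12$. Define
$$\Lambda(t)=\log\frac{1+\nu t}{\epsilon},\qquad L_*(t)=(\nu t)^{-\frac1{2-s}}+\Big(\frac{\Lambda(t)}{\nu t}\Big)^{1/2},\qquad \Gamma(t)=\nu t^2\min\{t,L_*(t)\}.$$

**Theorem 1.** *For all $s\in[0,1)$ and $\lambda>\lambda'>0$ there are $\epsilon_0,\nu_0,c,C,K,\lambda_*>0$ such that the following hold whenever $\nu\le\nu_0$ and $0<\epsilon\le\epsilon_0\nu^\beta$.*

*(i) Upper bound. If $\|\omega_{in}\|_{X^\lambda}\le\epsilon$, then for all $t\ge0$*
$$\|\omega_{\neq}(t)\|_2+\langle t\rangle\|U^x_{\neq}(t)\|_2+\langle t\rangle^2\|U^y(t)\|_2\le C\epsilon e^{-c\Gamma(t)},\tag{1.3}$$
*and also $\|e^{\lambda'|\nabla|^s}f_{\neq}(t)\|_{H^{10}}\le C\epsilon e^{-c\Gamma(t)}$.*

*(ii) Lower bound. For every $T>0$ there is a real datum with $\|\omega_{in}\|_{X^\lambda}\le\epsilon$ and*
$$\|\omega_{\neq}(T)\|_2\ge c\,\epsilon\, e^{-C\Gamma(T)}.$$

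*(iii) Rough data. Let $s>0$ and $\omega_{in}=\omega_S+\omega_R$, where*
$$\|U_{in}\|_2+\|\omega_S\|_{\mathcal G^\lambda}+e^{K\nu^{-s/(2-s)}}\|\omega_R\|_2\le\epsilon .\tag{1.4}$$
*Then $\|\omega(1)\|_{X^{\lambda_*}}\le C\epsilon$, and (1.3) holds.*

For $s\ge\frac12$ and fixed $\epsilon$, the exponent is
$$\Gamma(t)\approx\begin{cases}\nu t^3,& t\le\nu^{-1/(3-s)},\\ t\,(\nu t)^{\frac{1-s}{2-s}},&\nu^{-1/(3-s)}\le t\le\nu^{-1},\\ \sqrt{\nu t^3\log(1+\nu t)},& t\ge\nu^{-1}.\end{cases}$$
For every $s$, including the Sobolev case $s=0$, we have $\Gamma(t)\ge(\nu^{1/3}t)^{3/2}$ once $t\ge\nu^{-1/3}$.

As $t\to\infty$ we can identify the constant in the exponent, with no assumption of smallness or Gevrey regularity.

**Theorem 2.** *Fix $\nu\in(0,1]$. For every $\omega_{in}\in X$,*
$$\limsup_{t\to\infty}\frac{\log\|\omega_{\neq}(t)\|_2}{\sqrt{\nu t^3\log t}}\le-\frac2{\sqrt3}.\tag{1.5}$$
*In $X$, and in each $X^\lambda$, equality holds on a dense $G_\delta$ set of data. On a dense set of data the quotient converges to $-2/\sqrt3$.*

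**Remark 1.** The datum in Theorem 1(ii) depends on $T$ and $\nu$. Theorem 2 shows that individual solutions also violate Kelvin's rate, for generic Gevrey data, however small. This answers the question in [BMV, Remark 1].

**Remark 2.** In [BMV] the rough part must be smaller than $\exp[-K_0\nu^{-\frac{3(1+\delta)s}{2(1-s)}}]$, and the optimal size is left open. For the Gevrey bound in (iii), the power $\frac s{2-s}$ cannot be lowered. Indeed, take an $x$-independent datum with frequencies $L\le|\xi|\le2L$, where $L$ is a small multiple of $\nu^{-1/(2-s)}$. It evolves by the heat equation, so
$$\|\omega(1)\|_{\mathcal G^{\lambda_*}}\ge e^{\lambda_*L^s-4\nu L^2}\|\omega_{in}\|_2\ge e^{c\nu^{-s/(2-s)}}\|\omega_{in}\|_2 .$$

**Remark 3.** Theorem 1 uses the boundedness of $f$ proved in [BMV, LMZ], but none of their decay estimates. We do not improve the threshold exponent $\beta$. Theorem 2 is independent of those papers.

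The proofs rest on three ideas.

- On a time interval of length comparable to $t$, the mean flow is analytic in a strip of width $\approx\nu tL_*(t)$, up to an error superlinear in $\omega_{\neq}$. We translate $y$ into this strip and back, which turns the shear into a damping term. Complex translations are classical for Stark operators [AH], and analytic Fourier weights go back to [FT]. The growth of analyticity radii like $\sqrt{t\log t}$ was found by Herbst and Skibsted [HS].
- For complex shear flows with one-sided spectrum, we arrange the Duhamel series as a sum of positive terms. Complex flows with one-sided spectrum were used to study singularities in [C, LS].
- Subharmonicity of $\log\|\omega_{\neq}(t)\|_2$ in the data carries the lower bounds from complex flows to real ones.

### 1.2 Notation and conventions

We write $g=\sum_kg_k(y)e^{ikx}$, $g_{\neq}=g-g_0$ and $g_k(y)=\int\hat g_k(\xi)e^{i\xi y}d\xi$. The multiplier $|\nabla|$ has symbol $|k|+|\xi|$, and $\langle t\rangle=(1+t^2)^{1/2}$. In §§2–5, implicit constants depend only on $s,\lambda,\lambda'$. We take $\epsilon_0\le e^{-1}$, so that $\Lambda\ge1\ge t\Lambda'$. It follows that $\Gamma(t)/t^3$ is nonincreasing. For real solutions, $\|\omega(t)\|_2$ is nonincreasing.

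## 2. Proof of Theorem 1

### 2.1 Instant regularization

**Proposition 2.1.** *Let $s>0$. If (1.4) holds with $K$ large and $\epsilon$ small, then $\|\omega(1)\|_{X^{\lambda_*}}\lesssim\epsilon$ for some $\lambda_*=\lambda_*(s,\lambda)>0$.*

*Proof.* Move the frequencies $|k|+|\xi|\le1$ of $\omega_R$ into $\omega_S$, and let $\omega^S$ be the solution with datum $\omega_S$. The standard Gevrey energy estimate with radius $\lambda e^{-Ct}$ is uniform in $\nu$; see step (b) in the proof of [BMV, Proposition 2.1]. It gives $\|\omega^S(t)\|_{X^{\lambda_1}}\lesssim\epsilon$ on $[0,1]$ for some $\lambda_1>0$.

The difference $d=\omega-\omega^S$, with velocity $U^d$, solves
$$\partial_td+y\partial_xd+U^S\cdot\nabla d+U^d\cdot\nabla\omega^S+\nabla\cdot(U^dd)=\nu\Delta d .$$
For $p=(k,\xi)$ let $M(t,p)=e^{\lambda_1t|p|^s}$, and set
$$Z=\|Md\|_2^2+\|U^d\|_2^2\approx\|MU^d\|_{H^1}^2,\qquad Y=\|\nabla Md\|_2 .$$
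The weight is submultiplicative and satisfies
$$|(\partial_t-k\partial_\xi)M|\lesssim|p|^sM,\qquad |M(p)-M(q)|\,|q|\lesssim|p-q|\,|q|^sM(p-q)M(q).$$
These bounds persist when $|p|$ is replaced by $\min\{|p|,N\}$ in $M$, which justifies the following computation.

The derivatives of $M$ and the commutator with $U^S\cdot\nabla$ contribute $O(Y^sZ^{1-s/2})$ to $Z'$. The term $U^d\cdot\nabla\omega^S$ and the energy estimate for $U^d$ contribute $O(Z)$. Finally, $\|M(U^dd)\|_2\lesssim\|MU^d\|_{H^1}\|Md\|_{H^1}$. Hence
$$Z'+2\nu Y^2\lesssim Y^sZ^{1-s/2}+Z+Z^{1/2}(Y^2+Z).$$
As long as $Z^{1/2}\le c\nu$, Young's inequality gives $Z'\le C\nu^{-s/(2-s)}Z$. Since $Z(0)\lesssim\|\omega_R\|_2^2$, for large $K$ we get $Z^{1/2}\le c\nu\epsilon$ on $[0,1]$. Take $\lambda_*=\lambda_1/2$. ∎

### 2.2 Reduction to a linear problem

We use the following stability theorem.

**Proposition 2.2 (from [BMV, LMZ]).** *Let $s\in[0,1)$ and $\lambda>\lambda'>0$. There are $\epsilon_0,\nu_0>0$ such that, if $\nu\le\nu_0$ and $\|\omega_{in}\|_{X^\lambda}\le\epsilon\le\epsilon_0\nu^\beta$, then*
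$$\sup_{t\ge0}\|f(t)\|_{\mathcal G^{\lambda'}}\lesssim\epsilon .\tag{2.1}$$

For $s\le\frac12$ this is [LMZ, Theorem 1.1] with $\sigma=11$. For $s>\frac12$ it is [BMV, Theorem 1(i)] with no rough part; the mean-zero condition there is encoded in $U_{in}\in L^2$. Since $f_0=\omega_0=-\partial_yu_0$, the bound (2.1) also holds for $\omega_0$.

The mean flow solves
$$\partial_tu_0-\nu\partial_y^2u_0=R:=(U^y\omega_{\neq})_0 .\tag{2.2}$$
Given $T_1\ge0$, we split it for $t\ge T_1$ as
$$u_0=V+W,\qquad V(t)=e^{\nu(t-T_1)\partial_y^2}u_0(T_1).\tag{2.3}$$
Let $S_V(t,\tau)$ be the propagator, on functions of zero $x$-average, of
$$\partial_tw+(y+V)\partial_xw-V''\partial_x\Delta^{-1}w=\nu\Delta w .\tag{2.4}$$
For $T_1\le T_2\le T$ we then have
$$\omega_{\neq}(T)=S_V(T,T_2)\omega_{\neq}(T_2)+\int_{T_2}^TS_V(T,t)F(t)\,dt,\tag{2.5}$$
where
$$F=-(U_{\neq}\cdot\nabla\omega_{\neq})_{\neq}-W\partial_x\omega+W''U^y .$$

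### 2.3 The main estimates

The next three propositions are proved in §§3–5. For $a\ge0$ put
$$N_a(V)=\int e^{a|\xi|}\,|\xi|(1+|\xi|)^2\,|\hat V(\xi)|\,d\xi .$$

**Proposition 2.3 (Linear decay).** *Let $V\in L^\infty([t_1,t_2];L^2(\mathbb R))$ be complex valued, with $|\operatorname{Im}V|\le\nu$. Let $a\ge0$ be Lipschitz on $[t_1,t_2]$, with $a(t_1)=a(t_2)=0$. If $N_{a(t)}(V(t))\le\delta\le\frac1{50}$ on this interval, then*
$$\|S_V(t_2,t_1)\|_{L^2\to L^2}\le e^\pi\exp\int_{t_1}^{t_2}\Big(\frac{a'(t)^2}{4\nu}-(1-\delta)a(t)\Big)dt .$$

**Proposition 2.4 (The error is superlinear).** *In the setting of Proposition 2.2,*
$$\langle t\rangle\|U_{\neq}\|_2+\langle t\rangle^2\|U^y\|_2\lesssim\|f_{\neq}\|_{H^2}.\tag{2.6}$$
*Moreover, with $E(T_1,t)=\epsilon^{-1}\sup_{[T_1,t]}\|\omega_{\neq}\|_2\le1$,*
$$\|F(t)\|_2\lesssim\epsilon^2\langle T_1\rangle^{-1}E(T_1,t)^{3/2}.\tag{2.7}$$

**Proposition 2.5 (Linear lower bound).** *Let $\nu,\epsilon$ be as in Theorem 1, let $T>2L_*(T)$, and write $\Gamma=\Gamma(T)$. Then $\Gamma\ge1$ and $T\le e^{C\Gamma}$. There are a real solution $V$ of $\partial_tV=\nu V''$ and a real function $g=g_{\neq}$ such that*
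$$\|V'(0)\|_{X^\lambda}\le\tfrac\epsilon2,\qquad \|g\|_2\lesssim1,\qquad \|g\|_{X^\lambda}\le e^{C\Gamma},\qquad \|S_V(T,0)g\|_2\ge e^{-C\Gamma}.$$

### 2.4 Conclusion of the proof

*Proof of (i).* Fix $T>0$, and take $T_1=0.9\,T$ and $T_2=0.95\,T$. Let $a$ be the symmetric tent function on $[T_2,T]$ of height
$$a_*=c_0\Gamma(T)/T,\qquad c_0=\min\{\lambda',1/3200\}.$$
Write $\Lambda=\Lambda(T)$. Since $a_*\le c_0\big((\nu T)^{\frac{1-s}{2-s}}+\sqrt{\nu T\Lambda}\big)$, the weighted AM–GM inequality gives
$$a_*|\xi|\le c_0\big(|\xi|^s+2\nu T\xi^2+\Lambda\big)\le\lambda'|\xi|^s+\tfrac1{40}\nu T\xi^2+\tfrac14\Lambda .$$
On $[T_2,T]$ we have $t-T_1\ge T/20$. By Cauchy–Schwarz and (2.1),
$$N_{a_*}(V(t))\le e^{\Lambda/4}\!\int e^{-\nu T\xi^2/40}(1+|\xi|)^2e^{\lambda'|\xi|^s}|\hat\omega_0(T_1,\xi)|\,d\xi\lesssim \frac{e^{\Lambda/4}\epsilon}{(1+\nu T)^{1/4}}=\epsilon^{3/4}.$$
So Proposition 2.3 applies with $\delta=\frac1{50}$. With $\ell=T/20$ we have $\int a=a_*\ell/2$, and $\int a'^2/(4\nu)=a_*^2/(\nu\ell)\le a_*\ell/8$ because $a_*\le c_0\nu T^2$. Therefore
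$$\|S_V(T,T_2)\|\le e^\pi e^{-c_1\Gamma(T)},\qquad c_1=c_0/80 .$$
Taking $a=0$ gives $\|S_V(T,t)\|\le e^\pi$ for $t\in[T_2,T]$. Now (2.5) and (2.7) yield
$$\epsilon^{-1}\|\omega_{\neq}(T)\|_2\le e^\pi e^{-c_1\Gamma(T)}+C\epsilon\,E(0.9\,T,T)^{3/2}.$$

For $t\in[0.9\,T,T]$ we have $\frac32\Gamma(t)\ge\frac32(0.9)^3\Gamma(T)\ge\Gamma(T)$. Hence the continuous function
$$Q(T)=\sup_{t\le T}\epsilon^{-1}e^{c_1\Gamma(t)}\|\omega_{\neq}(t)\|_2$$
satisfies $Q(0)\le1$ and $Q\le e^\pi+C\epsilon Q^{3/2}$. For small $\epsilon$ it follows that $Q\le2e^\pi$ for all time.

Since $\|f_{\neq}\|_2=\|\omega_{\neq}\|_2$, interpolation with (2.1), used with a radius in $(\lambda',\lambda)$, gives the bound on $f_{\neq}$. Then (2.6) gives (1.3).

*Proof of (ii).* Suppose first that $T\le2L_*(T)$, so that $\Gamma(T)\ge\nu T^3/2$. Take $\omega_{in}=c\epsilon\operatorname{Re}(e^{ix}w_r)$, where $\hat w_r=r^{-1/2}\mathbf 1_{[0,r]}$ and $r\le1$. Let $\omega^K$ be the linear solution (1.2). As $r\to0$,
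$$\|\omega^K(T)\|_2\to c'\epsilon e^{-\nu(T+T^3/3)},\qquad \sup_{[0,T]}\|\nabla\omega^K\|_\infty\to0 .$$
Since $\|U(t)\|_2\le e^t\epsilon$, the $L^2$ estimate for the difference gives
$$\|\omega(T)-\omega^K(T)\|_2\le\int_0^T\|U\|_2\|\nabla\omega^K\|_\infty\,dt\to0 .$$
As $\nu T\le1+\nu T^3$, any sufficiently small $r$ proves the claim.

If $T>2L_*(T)$, take $V$ and $g$ from Proposition 2.5, and set
$$\omega_{in}=-V'(0)+\epsilon\kappa g,\qquad \kappa=e^{-C_1\Gamma(T)},$$
with $C_1$ large. Then $\|\omega_{in}\|_{X^\lambda}\le\epsilon$, and $V$ is the function in (2.3) for $T_1=0$. Since $N_0(V)\lesssim\epsilon$, we have $\|S_V\|\le e^\pi$. By (2.5) and (2.7), for $t\le T$,
$$\|\epsilon^{-1}\omega_{\neq}(t)-\kappa S_V(t,0)g\|_2\lesssim T\,E(0,t)^{3/2}.$$
Because $T\kappa^{1/2}$ is small, a continuity argument gives $E(0,T)\lesssim\kappa$. For large $C_1$ we conclude that
$$\epsilon^{-1}\|\omega_{\neq}(T)\|_2\ge\kappa\big(e^{-C\Gamma(T)}-CT\kappa^{1/2}\big)\ge\tfrac12\kappa e^{-C\Gamma(T)}.$$

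*Proof of (iii).* Apply Proposition 2.1, and then (i) from time $1$, with $\lambda_*$ and $C\epsilon$ in place of $\lambda$ and $\epsilon$. For $t\ge2$, replacing $(t,\epsilon)$ by $(t-1,C\epsilon)$ changes $\Gamma$ by a bounded factor. For $t\le2$, (1.3) follows from $\|\omega(t)\|_2\le\epsilon$. ∎

## 3. Linear decay: proof of Proposition 2.3

The modes in $x$ decouple, and by complex conjugation we may assume $k\ge1$. With $\rho=\xi-\zeta$, equation (2.4) reads
$$\big(\partial_t-k\partial_\xi+\nu(k^2+\xi^2)\big)\hat w(\xi)=-ik\int\hat V(\rho)\Big(1-\frac{\rho^2}{k^2+\zeta^2}\Big)\hat w(\zeta)\,d\zeta .\tag{3.1}$$
We combine the weight $e^{a\xi}$ with the usual arctangent multiplier (see e.g. [BVW]):
$$m(\xi)=e^{\arctan(\xi/k)},\qquad q(\xi)=\frac k{\sqrt{k^2+\xi^2}},\qquad h=m\,e^{a(t)\xi}\,\hat w .$$
After this conjugation, the left side of (3.1) has a bounded propagator on $L^2$ and the right side is a bounded operator. The Duhamel series thus shows that $h\in C([t_1,t_2];L^2)$. Since $km'/m=q^2$,
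$$\frac12\frac d{dt}\|h\|_2^2=\int\big(a'\xi-\nu\xi^2-\nu k^2-ka-q^2\big)|h|^2d\xi+\operatorname{Re}\iint(-ik)\hat V(\rho)\,\mathcal K\,h(\zeta)\overline{h(\xi)}\,d\zeta\, d\xi,$$
where
$$\mathcal K=1+(e^{a\rho}-1)+e^{a\rho}\Big(\frac{m(\xi)}{m(\zeta)}-1\Big)-e^{a\rho}\frac{m(\xi)}{m(\zeta)}\frac{\rho^2}{k^2+\zeta^2}.$$

By Plancherel, the first term of $\mathcal K$ contributes at most $k\|\operatorname{Im}V\|_\infty\|h\|_2^2\le\nu k^2\|h\|_2^2$. Since $|e^{a\rho}-1|\le a|\rho|e^{a|\rho|}$, the second contributes at most $\delta ka\|h\|_2^2$.

The function $1/q$ is $1$-Lipschitz and at least $1$, so $q(\xi')\le(1+|\xi-\xi'|)q(\xi)$. Consequently
$$k\Big|\frac{m(\xi)}{m(\zeta)}-1\Big|\le e^\pi\Big|\int_\zeta^\xi q^2\Big|\le e^\pi|\rho|(1+|\rho|)^2q(\xi)q(\zeta),\qquad \frac{k\rho^2}{k^2+\zeta^2}\le\rho^2(1+|\rho|)q(\xi)q(\zeta).$$
By Young's inequality, the last two terms contribute at most $2e^\pi\delta\|qh\|_2^2\le\|qh\|_2^2$.

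Using $a'\xi-\nu\xi^2\le a'^2/(4\nu)$, we obtain
$$\frac12\frac d{dt}\|h\|_2^2\le\Big(\frac{a'^2}{4\nu}-(1-\delta)a\Big)\|h\|_2^2 .$$
At $t_1$ and $t_2$ we have $h=m\hat w$, and $e^{-\pi/2}\le m\le e^{\pi/2}$. ∎

## 4. The error terms: proof of Proposition 2.4

Let $\theta=ty+\Phi$, so that $\omega_k=e^{-ik\theta}f_k$. By (2.1), $\partial_y\theta=t\sigma$ with $\|\sigma-1\|_{H^{11}}\lesssim\epsilon$. We argue by duality, as in [LZ]. Pair $\omega_k$ with a test function and integrate by parts $j$ times, using $e^{-ik\theta}=\frac i{kt\sigma}\partial_ye^{-ik\theta}$. This gives
$$\|\omega_k\|_{H^{-j}}\lesssim|kt|^{-j}\|f_k\|_{H^j},\qquad j=1,2 .$$
Since $\|U_k\|_2\lesssim\|\omega_k\|_{H^{-1}}$ and $\|U_k^y\|_2\lesssim|k|\|\omega_k\|_{H^{-2}}$, we get (2.6) for $t\ge1$. For $t\le1$ it is immediate.

Write $E=E(T_1,t)$. Interpolation with (2.1) gives $\|f_{\neq}\|_{H^j}\lesssim\epsilon E^{1-j/11}$ on $[T_1,t]$ for $0\le j\le11$.

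Let $\phi=\psi_{\neq}(t,x+\theta,y)$. Then $\|\nabla\phi\|_2\lesssim\|U_{\neq}\|_2+t\|U^y\|_2$. The change of variables preserves area, and hence Jacobians, so
$$\|U_{\neq}\cdot\nabla\omega_{\neq}\|_2=\|\nabla^\perp\phi\cdot\nabla f_{\neq}\|_2\lesssim\langle t\rangle^{-1}\|f_{\neq}\|_{H^2}\|f_{\neq}\|_{H^3}\lesssim\epsilon^2\langle t\rangle^{-1}E^{17/11}.$$

Next, $W$ solves (2.2) with $W(T_1)=0$. Therefore
$$\|W(t)\|_2\lesssim\int_{T_1}^t\|U^y\|_2\|f_{\neq}\|_\infty\,d\tau\lesssim\epsilon^2\langle T_1\rangle^{-1}E^{3/2}.$$
This controls $W\partial_x\omega$, because $\|\partial_x\omega\|_\infty=\|\partial_xf\|_\infty\lesssim\epsilon$.

Finally, $\|W\|_{H^{12}}\lesssim\|W\|_2+\|W'\|_{H^{11}}\lesssim\epsilon$ by (2.1). Hence $\|W''\|_\infty\lesssim\|W\|_2^{3/4}\|W\|_{H^{12}}^{1/4}\lesssim\epsilon E^{9/8}$, and
$$\|W''U^y\|_2\lesssim\epsilon^2\langle t\rangle^{-2}E^{9/8+9/11}.$$
All three powers of $E$ are at least $\frac32$, which proves (2.7). ∎

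## 5. Lower bounds for the linear problem

Consider (3.1) with $k=1$ and the complex heat flow
$$\hat V(t,\rho)=\pm i\,v(\rho)e^{-\nu t\rho^2},\tag{5.1}$$
where $v\in L^2$ is nonnegative and compactly supported in $[0,\infty)$. The Duhamel series converges absolutely in $L^1_\xi$. Write $\eta_j=\eta_0+\rho_1+\dots+\rho_j$, $t_0=0$ and $t_{n+1}=T$. For any interval $J$,
$$\int_J\hat w(T,\xi)\,d\xi=\sum_{n\ge0}\int\hat w_{in}(\eta_0)\,\mathbf 1_J(\eta_n-T)\,I_n\prod_{j=1}^nv(\rho_j)\,d\rho_j\,d\eta_0,\tag{5.2}$$
where
$$I_n=\int_{0<t_1<\dots<t_n<T}e^{-\mathcal A}\prod_{j=1}^n\Big[\pm\Big(1-\frac{\rho_j^2}{1+(t_j-\eta_{j-1})^2}\Big)\Big]dt_j,$$
$$\mathcal A=\nu\sum_{j=1}^nt_j\rho_j^2+\nu\sum_{j=0}^n\int_{t_j}^{t_{j+1}}\big(1+(\eta_j-t)^2\big)dt .$$

### 5.1 Low frequency shear flows

**Lemma 5.1.** *Take the sign $+$, $\operatorname{supp}v\subset[0,\frac12]$, $\hat w_{in}=\mathbf 1_{[0,1]}$ and $T\ge2$. Suppose that $b:[0,T]\to[0,\infty)$ is nondecreasing and*
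$$\frac34\int\rho\,v(\rho)\,e^{b(t)\rho-\nu(t+1)\rho^2}d\rho\ge1\qquad(0\le t\le T).\tag{5.3}$$
*Then $\int_{-1}^0\hat w(T,\xi)\,d\xi\ge\exp\big(-2\nu T-\int_0^Tb\big)$.*

*Proof.* Every bracket in $I_n$ is at least $\frac34$, so we may discard any part of (5.2). Keep only the paths with $\eta_{n-1}<T-1\le\eta_n$ and the times $t_j\in(\eta_{j-1},\eta_j)$. Then $\eta_n-T\in[-1,0]$, and $|\eta_j-t|\le1$ on $[t_j,t_{j+1}]$. Hence
$$I_n\ge e^{-2\nu T}\prod_{j=1}^n\tfrac34\rho_j\,e^{-\nu(\eta_{j-1}+1)\rho_j^2}.$$
Let $\pi_t(d\rho)$ be the probability measure proportional to the integrand in (5.3). Since $\sum_jb(\eta_{j-1})\rho_j\le\int_0^Tb$,
$$I_n\prod_jv(\rho_j)\,d\rho_j\ge e^{-2\nu T-\int_0^Tb}\prod_j\pi_{\eta_{j-1}}(d\rho_j).$$
Summed and integrated over the retained paths, the last product is the probability that the Markov chain with steps $\pi_\eta$ crosses $T-1$. This probability is $1$, because the measures $\pi_t$, $t\le T$, are all bounded below by a fixed positive multiple of $\rho v(\rho)\,d\rho$. ∎

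### 5.2 High frequency shear flows

For large $\rho_j$ the brackets change sign. We show that the times near the critical times $t_j=\eta_{j-1}$ dominate.

**Lemma 5.2.** *There is a universal $L_0\ge2$ with the following property. Take the sign $-$, $L\ge L_0$, $v=\delta L^{-1}\mathbf 1_{[L,2L]}$ with $0<\delta\le1$, $\hat w_{in}=\mathbf 1_{[L,L+1]}$ and $T\ge2L$. Then*
$$\int_{-2L}^0\hat w(T,\xi)\,d\xi\ge\tfrac12\,\delta^{T/L}e^{-7\nu T^2L}.$$

*Proof.* Fix a path with $0\le T-\eta_n\le2L$. Then $n\le T/L$. Since $\partial_{t_j}\mathcal A=2\nu\rho_j(t_j-\eta_{j-1})$,
$$\mathcal A=\mathcal A_0+\nu\sum_j\rho_j(t_j-\eta_{j-1})^2,$$
where $\mathcal A_0$ is the value at $t_j=\eta_{j-1}$. It satisfies $\mathcal A_0\le4n\nu TL^2+\nu T(1+4L^2)\le7\nu T^2L$. Thus $I_n=e^{-\mathcal A_0}G_n(T)$, where $G_0=1$ and
$$G_j(t)=\int_0^tp_j(\tau-\eta_{j-1})G_{j-1}(\tau)\,d\tau,\qquad p_j(r)=\Big(\frac{\rho_j^2}{1+r^2}-1\Big)e^{-\nu\rho_jr^2}.$$

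We claim that there are numbers $m_j\ge1$ such that
$$|G_j(t)|\le13\,m_je^{(t-\eta_j)/L}\ \text{ for }t\ge0,\qquad G_j(t)\ge\tfrac12m_j\ \text{ for }-\tfrac L2\le t-\eta_j\le2L .\tag{5.4}$$
For $j=0$ take $m_0=1$. Assume (5.4) for $j-1$. We have $p_j>0$ for $|r|\le L/2$, and $|p_j|\le15$ elsewhere. For large $L$ we also have $\int_{|r|\le L^{-1/2}}p_j\ge L^{3/2}/10$. Therefore
$$m_j:=\int_{|r|\le L/2}p_j(r)\,G_{j-1}(\eta_{j-1}+r)\,dr\ge\tfrac1{20}L^{3/2}m_{j-1}.$$
Split the integral defining $G_j(t)$ in two.

- The part with $|\tau-\eta_{j-1}|\le L/2$ lies in $[0,m_j]$. It vanishes for $t-\eta_j\le-5L/2$ and equals $m_j$ for $t-\eta_j\ge-L/2$.
- The remaining part has absolute value at most $195\,Lm_{j-1}e^{(t-\eta_{j-1})/L}$. For large $L_0$, this is at most $\frac1{20}m_je^{(t-\eta_j)/L}$.

Since $e^{5/2}+\frac1{20}<13$ and $1-\frac{e^2}{20}>\frac12$, this proves (5.4).

It follows that $I_n\ge\frac12e^{-7\nu T^2L}$ for every path contributing to (5.2) with $J=[-2L,0]$. Moreover, $\prod_jv(\rho_j)\,d\rho_j$ is $\delta^n\ge\delta^{T/L}$ times the law of $n$ independent uniform steps in $[L,2L]$. A walk with such steps, started at $\eta_0\le T$, must visit $[T-2L,T]$. Summing over $n$ proves the lemma. ∎

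### 5.3 Proof of Proposition 2.5

Write $L_*=L_*(T)$, $\Lambda=\Lambda(T)$ and $B=\nu TL_*^2$. Then
$$B\ge\max\{L_*^s,\Lambda\}\ge1,\qquad \Gamma=BT/L_*\ge B .$$
From $T>2L_*\ge2(\nu T)^{-1/2}$ we get $T\ge2$ for small $\nu$, and also $\nu T\le\Gamma$.

We next check that $|\log L_*|\lesssim B$. If $L_*\le1$, then $\log(1/L_*)\le\Lambda$. If $L_*>1$ and $s>0$, then $\log L_*\lesssim L_*^s$. If $L_*>1$ and $s=0$, then $L_*^2\le B/\nu$, and $\log(1/\nu)\le3\Lambda$ because $\epsilon\le\nu^{1/3}$. In particular, $\log T=\log(T/L_*)+\log L_*\lesssim\Gamma$.

Let $L=L_*$ if $L_*\ge L_0$, and $L=L_*/(4L_0)$ otherwise. In (5.1) take
$$v=\delta L^{-1}\mathbf 1_{[L,2L]},\qquad \delta=e^{-C_0B}.$$
We have $\epsilon\ge e^{-B}$ and $\|V'(0)\|_{X^\lambda}\lesssim\delta L^{-1/2}\langle L\rangle^{12}e^{2\lambda L^s}$. For large $C_0$ it follows that
$$\|V'(0)\|_{X^\lambda}\le\epsilon/6,\qquad \delta\langle L\rangle^2\le1/L .$$
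If $L_*\ge L_0$, apply Lemma 5.2. Otherwise apply Lemma 5.1 with the constant $b=L^{-1}\log\frac2{\delta L}+8\nu TL\lesssim B/L$. In both cases Cauchy–Schwarz gives $\|w(T)\|_2\ge e^{-C\Gamma}$.

It remains to make the shear real. Put $V_z=\operatorname{Re}V+z\operatorname{Im}V$, so that $V_i=V$, and let $w_z$ be the corresponding solution with datum $w_{in}$. The map $z\mapsto w_z(T)\in L^2$ is entire, so $\log\|w_z(T)\|_2$ is subharmonic. For $|z|\le2$, the $L^2$ energy estimate gives
$$\|w_z(T)\|_2\lesssim\exp\big(CT\delta\langle L\rangle^2\big)\le e^{C\Gamma}.$$
Let $\vartheta>0$ be the harmonic measure of $[-2,2]$ at $i$ in the upper half-disc of radius $2$. The maximum principle gives
$$-C\Gamma\le\log\|w_i(T)\|_2\le\vartheta\max_{z\in[-2,2]}\log\|w_z(T)\|_2+C\Gamma .$$
Hence $\|w_z(T)\|_2\ge e^{-C'\Gamma}$ for some real $z\in[-2,2]$. The shear $V_z$ and the function $g=\operatorname{Re}(e^{ix}w_{in})$ have the required properties. ∎

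## 6. Proof of Theorem 2

In this section constants may depend on $\nu$. For large $t$ set
$$H(t)=\frac2{\sqrt3}\sqrt{\nu t^3\log t},\qquad \mu(t)=\frac{\log\log t}{\log t},\qquad D=\mu H .$$
Note that $H'(t)=\sqrt{3\nu t\log t}\,(1+O(\mu))$.

We allow data in the complexification $X_{\mathbb C}$. By the bound $\|U\omega\|_2\le\|U\|_4\|\omega\|_4$, the usual Picard iteration solves (1.1) locally in $C_tX_{\mathbb C}\cap L^2_tH^1$. The solution depends holomorphically on the datum and continues as long as its $X$ norm is bounded.

### 6.1 The upper bound

**Proposition 6.1.** *There are $\varrho,K_1,t_*>0$ such that every complex datum with $\|\omega_{in}\|_X<\varrho$ has a global solution, $\|\omega_{\neq}\|_2$ is nonincreasing, and*
$$\|\omega_{\neq}(t)\|_2\le e^{-H(t)+K_1D(t)}\qquad(t\ge t_*).\tag{6.1}$$

*Proof. Step 1: exponential decay.* We have $(U\omega)_{\neq}=(U\omega_{\neq})_{\neq}+U_{\neq}\omega_0$ and $\|\omega_{\neq}\|_4+\|U_{\neq}\|_\infty\lesssim\|\nabla\omega_{\neq}\|_2$. So $\|(U\omega)_{\neq}\|_2\lesssim\|\omega\|_X\|\nabla\omega_{\neq}\|_2$. While $\|\omega\|_X$ is small, it follows that
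$$\frac d{dt}\|\omega_{\neq}\|_2^2+\nu\|\nabla\omega_{\neq}\|_2^2\le0 .\tag{6.2}$$
Since $\|k\psi_k\|_\infty\lesssim\|\omega_k\|_2$, this gives $\|R(t)\|_2\lesssim\|\omega_{\neq}(t)\|_2^2\le\varrho^2e^{-\nu t}$. By (2.2), $\|u_0\|_{H^1}\lesssim\varrho$. A continuity argument shows that the solution is global, with $\|\omega\|_X\lesssim\varrho$.

*Step 2: the error.* Let $T$ be large, $T_1=0.81\,T$ and $T_2=0.9\,T$, and use (2.3) and (2.5). By (6.2) and the $L^2$ regularity of the heat equation,
$$\int_{T_1}^T\|\nabla\omega_{\neq}\|_2^2\,dt+\|W\|_{L^\infty_tL^2}+\|W''\|_{L^2_tL^2}\lesssim\|\omega_{\neq}(T_1)\|_2^2 .$$
As $\|F\|_2\lesssim\|\nabla\omega_{\neq}\|_2^2+\|W\|_{H^2}\|\nabla\omega_{\neq}\|_2$, we get
$$\int_{T_1}^T\|F\|_2\,dt\lesssim T\|\omega_{\neq}(T_1)\|_2^2 .$$

*Step 3: the strip of analyticity.* Let $\alpha(t)^2=\nu t\,(3\log t-8\log\log t)$. For $0\le\tau\le0.9\,t$ and $t$ large,
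$$\frac{\alpha(t)^2}{4\nu(t-\tau)}\le\frac34\log t-2\log\log t+\frac{\nu\tau}2 .$$
Completing the square and using Cauchy–Schwarz, for $g\in L^2(\mathbb R)$ we obtain
$$N_{\alpha(t)}\big(e^{\nu(t-\tau)\partial_y^2}g\big)\lesssim t^{-3/4}(\log t)^{1/2}e^{\frac{\alpha(t)^2}{4\nu(t-\tau)}}\|g\|_2\le(\log t)^{-3/2}e^{\nu\tau/2}\|g\|_2 .$$
Apply this to
$$V(t)=e^{\nu t\partial_y^2}u_0(0)+\int_0^{T_1}e^{\nu(t-\tau)\partial_y^2}R(\tau)\,d\tau .$$
We find $N_{\alpha(t)}(V(t))\le1/\log T$ on $[T_2,T]$. Also $\|V\|_\infty\le\nu$ when $\varrho$ is small.

*Step 4: iteration.* Use Proposition 2.3 with $\delta=1/\log T$ and $a(t)=\min\{\alpha(t),\,t-T_2,\,T-t\}$. Then $|a'|\le1$ and $\int a\ge\int\alpha-\alpha(T)^2$. Since $\alpha=H'(1+O(\mu))$, formula (2.5) gives
$$\|\omega_{\neq}(T)\|_2\le e^{H(T_2)-H(T)+C_2D(T)}\|\omega_{\neq}(T_2)\|_2+CT\|\omega_{\neq}(T_1)\|_2^2 .$$
Take $K_1=10C_2+10$, and suppose that (6.1) holds at $T_1$ and $T_2$. For large $T$ we have $D(T_2)\le0.9\,D(T)$ and $2H(T_1)\ge1.4\,H(T)$. So there is a $T_0$, independent of $\varrho$, such that for $T\ge T_0$ each term on the right is at most $\frac12e^{-H(T)+K_1D(T)}$.

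Finally, shrink $\varrho$ so that $\varrho\le e^{-H(T_0)}$. Then (6.1) holds on $[0.81\,T_0,T_0]$, and by induction at all later times. ∎

Every real solution tends to $0$ in $X$. Indeed, the enstrophy identity gives $\|R\|_2\lesssim\|\nabla\omega\|_2^2\in L^1(0,\infty)$. By (2.2), $u_0(t)\to0$ in $L^2$ and $\int_0^\infty\|\omega_0\|_2^2\,dt<\infty$. Thus the nonincreasing function $\|\omega\|_2^2$ is integrable, and so tends to $0$.

Let $\mathcal O\subset X_{\mathbb C}$ be the set of data whose solution lies in the ball $\{\|\omega\|_X<\varrho\}$ at some time. This set is open, and it contains $X$ and the ball. For each $t$, the map $\omega_{in}\mapsto\omega(t)$ is holomorphic on $\mathcal O$. A bounded shift in time changes $H$ by $O(D)$. Hence on each compact subset of $\mathcal O$, both (6.1) and the monotonicity of $\|\omega_{\neq}\|_2$ hold for $t\ge t_*$, with uniform $K_1$ and $t_*$. In particular, (1.5) is proved.

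### 6.2 A complex solution with the exact rate

In (5.1) take the sign $+$ and
$$v(\rho)=\delta\rho^{-1/2}|\log\rho|^{-1}\mathbf 1_{(0,1/2)}(\rho)\in L^2 .$$
Let $\hat w_{in}=\mathbf 1_{[0,1]}$ and $P=-V'(0)+\delta e^{ix}w_{in}$, with $\delta$ so small that $\|P\|_X\le\varrho/2$.

The solution $\omega^P$ of (1.1) with datum $P$ contains only modes $k\ge0$, since this is true of all Picard iterates. Hence $R=0$, the mean flow is exactly $V$, and the mode $k=1$ solves (3.1) exactly.

For large $t$, let $b(t)^2=\nu(t+1)(3\log t+8\log\log t)$ and $\rho_*=b(t)/(2\nu(t+1))$. On $[\rho_*,\rho_*+t^{-1/2}]$ we have
$$e^{b(t)\rho-\nu(t+1)\rho^2}\gtrsim t^{3/4}(\log t)^2,\qquad \rho\,v(\rho)\gtrsim\frac{\delta\,t^{-1/4}}{\log t}.$$
So the integral in (5.3) is $\gtrsim\delta\log t$, and (5.3) holds for all $t$ beyond some $t_0$. It also holds for $t\le t_0$ if we set $b(t)=b(t_0)$ there. Since $\int_0^Tb=H(T)+O(D(T))$, Lemma 5.1 gives
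$$\|\omega^P_{\neq}(T)\|_2\ge e^{-H(T)-CD(T)}\qquad\text{for large }T.\tag{6.3}$$

### 6.3 Real solutions

Write $P=P_1+iP_2$ with $P_1,P_2$ real. Both have compact Fourier support, so they belong to every $X^\lambda$. Given $\omega_{in}\in X$ and $\kappa>0$, define
$$\gamma(z)=P_1+\frac z\kappa P_2+\frac{z^2+\kappa^2}{1+\kappa^2}\Big(\omega_{in}-P_1-\frac{P_2}\kappa\Big).$$
Then $\gamma(z)$ is real for real $z$, $\gamma(1)=\omega_{in}$ and $\gamma(i\kappa)=P$. On the segment $[0,i\kappa]$ we have $\|\gamma\|_X\le\varrho/2+O(\kappa)$, which is less than $\varrho$ for small $\kappa$. Hence there is a bounded domain $\Omega\supset[0,1]\cup[0,i\kappa]$ with $\gamma(\overline\Omega)\subset\mathcal O$.

Let $\omega^z$ be the solution with datum $\gamma(z)$. By §6.1, for large $t$ the function
$$g_t(z)=K_1\mu(t)-1-\frac{\log\|\omega^z_{\neq}(t)\|_2}{H(t)}$$
is nonnegative and superharmonic on $\Omega$. By (6.3), $g_t(i\kappa)\le C\mu(t)$. Lemma A.1 below then gives
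$$\int_0^1g_t(z)^2\,dz\le C\mu(t)^2 .$$

Take $t_j=\exp(j^{2/3})$. Then $\sum_j\mu(t_j)^2<\infty$, so $g_{t_j}(z)\to0$ for almost every $z\in[0,1]$. Since $H(t_{j+1})/H(t_j)\to1$ and $\|\omega^z_{\neq}\|_2$ is eventually nonincreasing,
$$\lim_{t\to\infty}\frac{\log\|\omega^z_{\neq}(t)\|_2}{H(t)}=-1\qquad\text{for a.e. }z\in[0,1].$$
As $z\to1$, $\gamma(z)\to\omega_{in}$ in $X$, and also in $X^\lambda$ if $\omega_{in}\in X^\lambda$. This proves the density statement.

Finally, the set where equality holds in (1.5) is
$$\bigcap_{n\ge2}\ \bigcup_{t>n}\Big\{\omega_{in}:\ \|\omega_{\neq}(t)\|_2>e^{-(1+1/n)H(t)}\Big\}.$$
It is a $G_\delta$ set, and we have just shown that it is dense. ∎

## Appendix A. A Harnack inequality along a segment

The following fact from potential theory is standard.

**Lemma A.1.** *Let $\Omega\subset\mathbb C$ be a bounded domain containing $[0,1]$ and a point $z_*$. Every nonnegative superharmonic function $g$ on $\Omega$ satisfies $\|g\|_{L^2(0,1)}\le Cg(z_*)$, where $C=C(\Omega,z_*)$.*

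*Proof.* We may assume $g(z_*)<\infty$. By the Riesz decomposition [R],
$$g=h+\int G(\cdot,\zeta)\,d\sigma(\zeta),$$
where $h\ge0$ is harmonic, $\sigma$ is a positive measure and $G$ is the Green function of $\Omega$. Harnack's inequality handles $h$. By Minkowski's inequality, it remains to show that $\|G(\cdot,\zeta)\|_{L^2(0,1)}\le CG(z_*,\zeta)$.

Choose a domain $\Omega'\Subset\Omega$ containing $[0,1]$ and $z_*$. If $\zeta\notin\Omega'$, apply Harnack's inequality in $\Omega'$. If $\zeta\in\Omega'$, then $G(z_*,\zeta)\ge c$, while $G(z,\zeta)\le\log(\operatorname{diam}\Omega/|z-\zeta|)$ is bounded in $L^2(0,1)$. ∎
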